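\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newcommand{\prf}{\noindent\textsl{Proof:}\ }
\newcommand{\finprf}{\null\hfill\rule{5pt}{5pt}\par\medskip}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cL}{\mathcal L}
\newcommand{\bG}{\overline G}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\LARGE\sffamily Independent KPZ fixed points in the multi-species\\[1ex] TASEP with different hopping rates}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine the large-scale fluctuations of the multi-species totally asymmetric simple exclusion process with different hopping rates, whose $R$-matrix comes from the Baxterisation of Cramp\'e, Frappat, Ragoucy and Vanicat. For any number of species, all positive rates in this family and all positive densities, the normal modes converge to independent KPZ fixed points. For the stationary Arndt--Heinzel--Rittenberg and Karimipour models, this proves the predictions of nonlinear fluctuating hydrodynamics: Baik--Rains statistics for each mode, and a diagonal two-point function with Pr\"ahofer--Spohn peaks.
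\end{abstract}

\section*{Introduction}

The Baxterisation of \cite{CFRV} produces $R$-matrices depending separately on two spectral parameters. Its main physical application is Cantini's multi-species Totally Asymmetric Simple Exclusion Process (TASEP) with different hopping rates \cite{C08,C16}, and \cite{CFRV} ends with the problem of solving the models obtained in this way. The stationary state on a finite ring is now well studied: in particular, the Schubert positivity conjectured in \cite{LW} has been proved in \cite{Def}. Much less is known about the dynamics.

The expected behaviour is given by nonlinear fluctuating hydrodynamics \cite{vB,Sp}. In a one-dimensional system with several conserved quantities, certain combinations of the densities, the normal modes, travel at different velocities. The \emph{decoupling hypothesis} says that each mode with a non-zero self-coupling fluctuates as a one-component system of the Kardar--Parisi--Zhang (KPZ) class, although the modes interact. Ferrari, Sasamoto and Spohn \cite{FSS} worked out this prediction and tested it numerically on the totally asymmetric Arndt--Heinzel--Rittenberg (AHR) model \cite{AHR}, which is the three-species case of the process studied here.

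The rigorous results known to us are of three kinds. For weakly asymmetric systems, stochastic Burgers equations have been derived \cite{BFS,CGMO}. When all rates are equal, merging species gives an ordinary exclusion process, so that each mode is autonomous; see \cite{ACH} for the scaling limit and \cite{FG} for the decoupling of two-point functions. Finally, for the AHR model with one relation between the rates and a step--Bernoulli initial state, a crossing probability was computed by Bethe ansatz and shown to converge to the product of a Tracy--Widom and a Gaussian distribution \cite{CGHSU}.

We prove the decoupling hypothesis for the whole family of rates (see theorem \ref{th:main}). For any number of species and a large class of initial states, the modes converge, jointly in space and time, to independent KPZ fixed points. We then deduce the stationary predictions (see theorem \ref{th:stat}), in particular for the AHR model with arbitrary rates. To our knowledge, this is the first such result at fixed asymmetry for a system whose modes are not autonomous.

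The proof represents a configuration by a path in $\ZZ^n$ and compares each mode with a last passage percolation on a two-dimensional surface containing this path. The surface changes with time. The law of the passage times does not feel this change, because exponential queues are interchangeable \cite{Web}.

\section{The model and its normal modes}

\subsection{Definition of the model}

\begin{defi}
Let $n\ge2$ and let $x_1,\dots,x_{n-1},y_2,\dots,y_n$ be real numbers with $x_\alpha>y_\beta$ whenever $\alpha<\beta$. Each site $k\in\ZZ$ carries a letter $\eta_t(k)\in\{1,\dots,n\}$, its species. Two adjacent letters $\alpha\beta$ with $\alpha<\beta$ are exchanged at rate $x_\alpha-y_\beta$.
\end{defi}

To make contact with \cite{CFRV}, set $\mathsf e_{\alpha\beta}=E_{\alpha\alpha}\otimes E_{\beta\beta}-E_{\beta\alpha}\otimes E_{\alpha\beta}$, $\mathsf S=\sum_{\alpha<\beta}x_\alpha\mathsf e_{\alpha\beta}$ and $\mathsf T=\sum_{\alpha<\beta}y_\beta\mathsf e_{\alpha\beta}$. The local Markov matrix $\mathsf T-\mathsf S$ is the derivative in $z'$, at $z=z'=0$, of the braided $R$-matrix
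\[
\check R(z,z')=(1-z'\mathsf S)(1-z\mathsf S)^{-1}(1-z\mathsf T)(1-z'\mathsf T)^{-1}
\]
of \cite[theorem 4.3]{CFRV}. For $n=3$ the three positive rates are arbitrary: this is the AHR model. The case $x_\alpha=y_\alpha$ for $1<\alpha<n$ is Karimipour's model \cite{Kar}.

The process is built as usual from independent Poisson clocks on the bonds. We shall use its \emph{finite speed of propagation}: the evolution at a site up to time $t$ depends only on the letters and clocks within distance $Ct$, except with probability exponentially small in $t$.

A \emph{path} is a sequence in $\ZZ^n$ whose steps are basis vectors $e_\alpha$. We encode the configuration by the path $\gamma_t$ with
\[
\gamma_t(k)-\gamma_t(k-1)=e_{\eta_t(k)},\qquad\gamma_0(0)=0,
\]
where an exchange $\alpha\beta\to\beta\alpha$ on the sites $k,k+1$ adds $e_\beta-e_\alpha$ to $\gamma(k)$. Thus $\gamma_0(k)-\gamma_t(k)$ is the vector of integrated currents through this bond.

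\subsection{Normal modes}

Fix densities $\rho_1,\dots,\rho_n>0$ with sum $1$. For $1\le r\le n-1$ and $N\in\RR^n$, set
\[
g_r(N;z)=\sum_{\alpha\le r}\frac{N_\alpha}{z-x_\alpha}+\sum_{\beta>r}\frac{N_\beta}{z-y_\beta}\,.
\]
On the interval $I_r=(\max_{\beta>r}y_\beta,\min_{\alpha\le r}x_\alpha)$, the function $g_r(\rho;\cdot)$ decreases from $+\infty$ to $-\infty$. Let $z_r$ be its zero, and define
\[
\ell_r(N)=g_r(N;z_r),\qquad q_r(N)=-\partial_zg_r(N;z_r),\qquad\chi_r=q_r(\rho)>0 .
\]
For $n=3$, the $z_r$ are, up to affine changes, the Riemann invariants of \cite{CZ}.

\begin{prop}\label{pr:modes}
The forms $\ell_1,\dots,\ell_{n-1}$ are coordinates on the hyperplane $\sum_\alpha N_\alpha=0$. Let $j$ be the vector of this hyperplane with $\ell_r(j)=-1$ for all $r$, and put $u_\alpha=j_\alpha/\rho_\alpha$ and $v_r=q_r(j)/\chi_r$. Then
\begin{equation}\label{eq:inter}
u_1>v_1>u_2>\dots>v_{n-1}>u_n .
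\end{equation}
\end{prop}
\prf First, $z_r>z_{r+1}$. Otherwise $z_r\in I_{r+1}$ and $y_{r+1}<z_r<x_{r+1}$, so that $g_{r+1}(\rho;z_r)<g_r(\rho;z_r)=0$, which contradicts $z_r\le z_{r+1}$.

Write $\rho u$ for the componentwise product. Let $V$ be the space of $u\in\RR^n$ with $\sum\rho_\alpha u_\alpha=0$ and $\ell_1(\rho u)=\dots=\ell_{n-1}(\rho u)$. Let $\mathcal C$ be the cone of weakly decreasing vectors, and suppose that $0\ne u\in V\cap\mathcal C$. Take a maximal block $u_a=\dots=u_b$ and put $N=u_a\rho-\rho u\neq0$. The functions $g_r(N;\cdot)$ with $a-1\le r\le b$ are one function $g$. It is positive and strictly convex on $(\max_{\beta>b}y_\beta,\min_{\alpha<a}x_\alpha)$, decreasing if $a=1$ and increasing if $b=n$. It takes the same value $-\ell_r(\rho u)$ at all the corresponding points $z_r$. This forces $a=b$, with $g'(z_{a-1})>0$ if $a>1$ and $g'(z_a)<0$ if $a<n$.

Hence $V\setminus\{0\}$ does not meet the boundary of $\mathcal C$. It contains $u\in\mathcal C$ and $-u\notin\mathcal C$, so it is disconnected and $\dim V=1$. The set of parameters $(x,y,\rho)$ for which $V\cap\mathcal C\ne\{0\}$ is therefore open. It is closed by compactness. It contains the points $x=1$, $y=0$, with $u_\alpha=1-\rho_\alpha-2\sum_{\beta<\alpha}\rho_\beta$. As the set of all parameters is convex, such a vector $u$ always exists.

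Normalise it by $\ell_r(\rho u)=-1$. The first claim follows from $\dim V=1$, and \eqref{eq:inter} follows from $g'(z_r)=\chi_r(v_r-u_a)$.
\finprf

The \emph{height} of the mode $r$ is
\begin{equation}\label{eq:h}
h_r(k,t)=t-\ell_r(\gamma_t(k))=-\ell_r\big(\gamma_t(k)-k\rho+tj\big),
\end{equation}
interpolated linearly in $k$. Its characteristic direction is $d_r=v_r\rho-j$, which satisfies $\ell_r(d_r)=1$ and $q_r(d_r)=0$. By \eqref{eq:inter}, the first $r$ components of $d_r$ are negative and the others are positive. Therefore
\[
\kappa_r=\tfrac12\,\partial_z^2g_r(d_r;z_r)>0 .
\]

\subsection{Decoupling}

Let $\cL(w',s';w,s)$ be the directed landscape \cite{DOV}. It has independent and stationary increments in time, which compose by maximisation over the intermediate point. For $f$ continuous with $f(w)\le C(1+|w|)$, the KPZ fixed point started from $f$ is \cite{MQR,NQR}
\[
\fh(s,w;f)=\max_{w'}\big[f(w')+\cL(w',0;w,s)\big].
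\]
We say that $f^T\to f$ \emph{tamely} if the convergence is locally uniform and $\sup_wf^T(w)/(1+|w|)$ stays bounded above. For random functions, we require convergence in law and tightness of this bound. The estimate of \cite[corollary 10.7]{DOV}, which bounds $|\cL(w',0;w,s)+(w-w')^2/s|$ by $s^{1/3}$ times logarithmic factors and a random constant, shows that $\fh(s,\cdot\,;f)$ is almost surely continuous in $(s,f)$, $s\ge0$, for tame convergence.

For a large parameter $T$, put $S_r=(\kappa_rT)^{1/3}$ and $\Lambda_r=2S_r^2/\chi_r$. The mode $r$, followed along the characteristic issued from $oT$ with $o\in\RR$, is
\[
\fh^T_{r,o}(s,w)=\frac{h_r(oT+v_rsT+\Lambda_rw,\;sT)-h_r(oT,0)}{S_r}\qquad(|w|\le T/\Lambda_r).
\]
Functions given on an interval are extended by constants. We can now state the main result.

\begin{thm}\label{th:main}
Let $\mathcal I$ be a finite set of pairs $(r,o)$. Consider deterministic initial states, depending on $T$, such that
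\begin{itemize}
\item[(a)] for every $K$, $\ \max_{|k|\le KT}|\gamma_0(k)-k\rho|=O(T^{3/5})$;
\item[(b)] for every $i\in\mathcal I$, $\ \fh^T_i(0,\cdot)$ converges tamely to a function $f_i$.
\end{itemize}
Then the $\fh^T_i$, $i\in\mathcal I$, converge jointly in law to \emph{independent} KPZ fixed points started from the $f_i$. The convergence holds for any finite set of times $s$, locally uniformly in $w$.
\end{thm}

For example, take a periodic initial state with densities $\rho$, and $o=-v_r$ for the mode $r$. Then $f_i=0$, and the $n-1$ variables $2^{2/3}h_r(0,T)/S_r$, which determine all the currents through the origin, converge to independent GOE Tracy--Widom variables.

By Skorokhod's representation along subsequences, the theorem also applies conditionally on a random initial state, provided that (a) holds in probability and (b) holds in law. The proof occupies the next three sections.

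\section{Last passage percolation in $\ZZ^n$}

We fix $r$ and drop it from the notation. The species $\alpha\le r$ are called \emph{particles} and the species $\beta>r$ \emph{holes}. Put $a_\alpha=x_\alpha-z_r>0$ for particles and $a_\beta=z_r-y_\beta>0$ for holes. A particle and a hole are exchanged at rate $a_\alpha+a_\beta$, and
\[
\ell(N)=\sum_{\beta>r}\frac{N_\beta}{a_\beta}-\sum_{\alpha\le r}\frac{N_\alpha}{a_\alpha},\qquad q(N)=\sum_{\alpha=1}^n\frac{N_\alpha}{a_\alpha^2}\,.
\]
A quantity is \emph{negligible} if it is $O(T^{-p})$ for every $p$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. All such bounds are uniform, so we may intersect polynomially many of these events. The letters $c,C$ denote positive constants, and $K$ is an arbitrary fixed constant.

\subsection{Grids}

Write $N\preceq N'$ if $N'_\alpha\le N_\alpha$ for particles and $N'_\beta\ge N_\beta$ for holes. The form $\ell$ is increasing for this order. The greatest lower bound of $N$ and $N'$ is denoted by $N\wedge N'$.

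\begin{defi}
A grid is a set of vertices $(P_i,Q_j)\in\ZZ^r\times\ZZ^{n-r}$, $i,j\in\ZZ$, where $P_i-P_{i-1}=-e_{\alpha(i)}$ and $Q_j-Q_{j-1}=e_{\beta(j)}$. The cell in row $i$ and column $j$ has bottom $(P_{i-1},Q_{j-1})$ and top $(P_i,Q_j)$. The cells carry independent exponential weights of rates $a_{\alpha(i)}+a_{\beta(j)}$.
\end{defi}

For vertices $N\preceq N'$, the passage time $G(N,N')$ is the largest total weight of a chain of cells from the cell with bottom $N$ to the cell with top $N'$, each step increasing $i$ or $j$ by one. It is $0$ if the rectangle between $N$ and $N'$ has no cell. We put
\[
\bG(N,N')=G(N,N')-\ell(N'-N).
\]

If every vertex of a finite path $\pi$ precedes every vertex of a finite path $\Gamma$, there is a grid containing both: join their projections on $\ZZ^r$ and on $\ZZ^{n-r}$ monotonically. The next lemma shows that the choice is irrelevant. It is the interchangeability property of \cite{Web}, in the form found in \cite{Dau,BEMSS}. We recall a proof using the involution of \cite{LS}.

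\begin{lem}\label{lem:grid}
Let $A$ be a finite set of vertices common to two grids. The joint law of the $G(N,N')$, for $N\preceq N'$ in $A$, is the same in both grids.
\end{lem}
\prf It is enough to exchange two adjacent rows (or columns) when no vertex of $A$ lies on the line between them. A chain between vertices of $A$ meets both rows or neither. So the weights $A_j,B_j$ of the two rows enter only through
\[
Y_{jj'}=\max_{j\le k\le j'}\,(A_j+\dots+A_k+B_k+\dots+B_{j'}).
\]
For integer weights, form the word $0^{A_1}1^{B_1}0^{A_2}1^{B_2}\cdots$ and match its letters as brackets, with $1$ opening and $0$ closing. Then $Y_{jj'}$ is the total length of the blocks $j,\dots,j'$ minus the number of matched pairs inside them. The unmatched letters read $0^p1^{p'}$; replace them by $0^{p'}1^p$. This involution preserves the matching. Hence each block keeps the form $0\cdots01\cdots1$, all $A_j+B_j$ and $Y_{jj'}$ are preserved, and $\sum A_j$ is exchanged with $\sum B_j$. For geometric weights of ratios $e^{-\eps(a_{\alpha(i)}+a_{\beta(j)})}$, it therefore maps one law to the other. Rescale by $\eps$ and let $\eps\to0$.
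\finprf

\subsection{Estimates}

The following two lemmas are proved in appendix \ref{app}. To a vertex $N$ we attach the coordinate $w(N)=q(N)/(2S^2)$, which increases along paths.

\begin{lem}\label{lem:pp}
Let $N\preceq N'$ with $1\le m=|N'-N|_1\le KT$, and write $q=q(N'-N)$. For every $\eps>0$, w.o.p.
\[
-Cq^2/m-T^\eps m^{1/3}\ \le\ \bG(N,N')\ \le\ -cq^2/m+T^\eps m^{1/3}.
\]
\end{lem}

\begin{lem}\label{lem:tight}
Let $\Pi,\Pi'$ be paths in a rectangle of size $O(T)$ of a grid, with vertices $N_0\in\Pi$, $N_0'\in\Pi'$ such that $N_0\preceq N_0'$ and $q(N_0),q(N_0')=O(1)$. For every $\mu>0$ there is a random variable $B$, tight as $T\to\infty$, such that
\[
\bG(N,N')/S\le B-\mu|w(N)|+(\mu+2)|w(N')|\qquad\text{for all }N\in\Pi,\ N'\in\Pi',\ N\preceq N'.
\]
\end{lem}

We use the scales
\[
D=T^{0.6},\qquad W=\lfloor T^{0.94}\rfloor,\qquad\tau=T^{0.95}.
\]
Fix an origin $k_0\in\ZZ$ and a constant $C_1$. For each $t$, choose a deterministic \emph{target} path
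\[
\Gamma_t(k)=td+(k_0+k)\rho+O(1),\qquad|k|\le W .
\]
A path $(\pi(k))_{|k|\le2W}$ is \emph{flat at time $s$} if $|\pi(k)-sd-(k_0+k)\rho|\le C_1D$ for all $k$. Suppose this holds and $\tau\le t-s\le KT$. Since $\tau\gg W$, the signs of the components of $d$ show that all of $\pi$ precedes all of $\Gamma_t$. Moreover $q(\Gamma_t(k)-\pi(k'))=\chi(k-k')+O(D)$, and $D^2/\tau\ll\tau^{1/3}$. Lemma \ref{lem:pp} thus gives, w.o.p.\ for all $k,k'$,
\begin{equation}\label{eq:par}
-C\frac{(k-k')^2}{t-s}-\mathcal E\le\bG(\pi(k'),\Gamma_t(k))\le-c\frac{(k-k')^2}{t-s}+\mathcal E,\qquad\mathcal E=T^{0.001}(t-s)^{1/3}.
\end{equation}
The central object of the proof is the random function
\begin{equation}\label{eq:X}
\begin{split}
X(\pi,s,t)(k)&=s+\max_{k'}G(\pi(k'),\Gamma_t(k))-\ell(\Gamma_t(k))\\
&=\max_{k'}\big[s-\ell(\pi(k'))+\bG(\pi(k'),\Gamma_t(k))\big].
\end{split}
\end{equation}
Its law is well defined by lemma \ref{lem:grid}. When $\pi$ is random, the weights are sampled afresh given $\pi$.

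\subsection{Scaling limit}

We use the theorem of Dauvergne and Vir\'ag \cite{DV} on homogeneous exponential last passage percolation. In our normalisation it reads as follows. Suppose that all rows have parameter $a$ and all columns have parameter $b$. Give the vertex $(i,j)$ the coordinates $w=(j/b^2-i/a^2)/(2S^2)$ and $s=(i/a^3+j/b^3)/S^3$. Then, as $S\to\infty$, $\bG/S$ converges in law to $\cL$, uniformly on compact sets of pairs of points with distinct times.

\begin{prop}\label{pr:lpp}
Let $k_0=0$ and $t/T\to s>0$. Let $\pi$ be flat at time $0$, with $\pi(0)=0$, and suppose that $w\mapsto-\ell(\pi(\Lambda w))/S$ converges tamely to $f$. Then $w\mapsto X(\pi,0,t)(\Lambda w)/S$ converges tamely to $\fh(s,\cdot\,;f)$.
\end{prop}
\prf The $k$-th vertex of $\pi$ or of $\Gamma_t$ has coordinate $w=k/\Lambda+o(1)$, uniformly, so we may use this coordinate throughout.

Since $q(d)=0$, we have $\sum_{\alpha\le r}|d_\alpha|/a_\alpha^2=\sum_{\beta>r}d_\beta/a_\beta^2=:Q$. Hence
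\[
d=\sum_{\alpha\le r<\beta}d^{\alpha\beta},\qquad d^{\alpha\beta}=c_{\alpha\beta}\,(a_\beta^2e_\beta-a_\alpha^2e_\alpha),\qquad c_{\alpha\beta}=\frac{|d_\alpha|\,d_\beta}{a_\alpha^2a_\beta^2Q}\,.
\]
Each term has $q(d^{\alpha\beta})=0$, and the numbers $s_{\alpha\beta}=s\,c_{\alpha\beta}(a_\alpha^{-1}+a_\beta^{-1})/\kappa$ add up to $s$. The least upper bound of $\pi$ is $O(W)$, and the greatest lower bound of $\Gamma_t$ is $td+O(W)$. By lemma \ref{lem:grid}, we may choose the grid so that these two vertices are joined by homogeneous rectangles placed corner to corner, one for each pair $(\alpha,\beta)$, with diagonal $t\,d^{\alpha\beta}+O(W)$. These corners have $q=O(W)$.

Through each rectangle draw two antidiagonals of cells, at distance $\tau$ after its first corner and before its last corner, and prolong them across the grid. Since $\tau\gg W$, their cells with bounded $w$ lie inside the rectangle, at distance of order $\tau$ from its boundary. Every chain from $\pi$ to $\Gamma_t$ crosses all these antidiagonals. Cutting it there counts a bounded number of weights twice, which is $o(S)$ w.o.p. So, up to $o(1)$, $X/S$ is obtained from the initial function by a bounded number of operations
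\begin{equation}\label{eq:op}
\varphi\ \longmapsto\ \max_w\,[\varphi(w)+\mathcal K(w,\cdot)],
\end{equation}
where $\mathcal K$ is the kernel $\bG/S$ of a slab (equal to $-\infty$ for unordered points).

By lemma \ref{lem:tight} with $\mu$ large, each operation preserves the linear upper bound, and on compact sets the maximum may be restricted to a compact set of $w$. There are two kinds of slabs. A slab between the two antidiagonals of one rectangle uses, for bounded $w,w'$, only the weights of this rectangle. These kernels converge by \cite{DV} to independent copies of $\cL(w,0;w',s_{\alpha\beta})$. The other slabs have thickness of order $\tau$. For bounded $w,w'$, lemma \ref{lem:pp} gives
\[
-C(w-w')^2\,T/\tau-o(1)\le\mathcal K(w,w')\le-c(w-w')^2\,T/\tau+o(1),
\]
so that \eqref{eq:op} does not change the limit of a tamely convergent sequence (this is slow decorrelation, as in \cite{CFP}). The composition law of $\cL$ concludes the proof.
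\finprf

\section{Comparison with the exclusion process}

\subsection{Backward equation}

Let $A$ and $\Gamma$ be finite sets of vertices of a grid, with at least one cell between any $N\in A$ and any $N'\in\Gamma$. For a bounded continuous function $\Phi$ on $\RR^\Gamma$, set
\[
F(A,s)=\EE\,\Phi\Big(\big(s+\max_{N\in A}G(N,N')\big)_{N'\in\Gamma}\Big).
\]
Only the minimal elements of $A$ matter. For such an element $N$, let $\lambda_N$ be the rate of the cell with bottom $N$, and let $A^N$ be obtained by replacing $N$ with its two upper neighbours in the grid. Every chain starting from a minimal element contains exactly one of these cells. Subtracting the smallest of their weights from all of them, and using the lack of memory, we get
\[
F(A,s)=\int_0^\infty e^{-u\sum_N\lambda_N}\sum_N\lambda_NF(A^N,s+u)\,du ,
\]
that is,
\begin{equation}\label{eq:back}
\partial_sF(A,s)+\sum_{N\text{ minimal}}\lambda_N\big[F(A^N,s)-F(A,s)\big]=0 .
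\end{equation}

Now let $A$ be a path. An interior vertex is minimal exactly when it is a \emph{corner}, that is, a particle step $\alpha$ followed by a hole step $\beta$. This gives two rules.
\begin{itemize}
\item[(R1)] At a corner, $\lambda_N=x_\alpha-y_\beta$, and $F(A^N,s)$ is the value of $F$ on the path with the two steps exchanged.
\item[(R2)] Exchanging two adjacent particle steps, or two adjacent hole steps, does not change $F$. Indeed, the vertex that moves is minimal neither before nor after, and lemma \ref{lem:grid} applies to the other vertices.
\end{itemize}
Apart from the two ends of the path, \eqref{eq:back} is therefore the backward equation of the multi-species process. A first consequence is an exact inequality.

\begin{lem}\label{lem:one}
Let $N_0$ be a vertex of $\gamma_0$ and let $N\in\ZZ^n$. Then
\[
\PP(N\text{ lies on }\gamma_s\text{ for some }s\le t)\le\PP\big(G(N_0\wedge N,N)\le t\big).
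\]
\end{lem}
\prf Give a letter $\alpha$ at site $k$ the label $\gamma(k)_\alpha$. Labels are conserved by the dynamics. Mark the particles $\alpha$ with labels in $(N_\alpha,(N_0)_\alpha]$ and the holes $\beta$ with labels in $((N_0)_\beta,N_\beta]$. The word of marked letters defines a path $\pi_s$ across the rectangle between $N_0\wedge N$ and $N$. At time $0$ all marked particles are to the left of all marked holes, so $\pi_0$ passes through $N_0\wedge N$. Once $\gamma$ has visited $N$, they are all to the right, and $\pi_s$ has no corner.

For $s\le t$, let $F(\pi,s)$ be the probability that the passage time from the corners of $\pi$ to $N$ is at most $t-s$; it is $1$ if there is no corner. It is continuous in $s\le t$ and satisfies \eqref{eq:back}, with a sum over corners in which every bracket is non-negative. A corner of $\pi_s$ is exchanged at rate $\lambda_N$ if its letters are adjacent in $\ZZ$, and at rate $0$ otherwise. By (R1) and (R2), $F(\pi_s,s)$ is a supermartingale. The claim follows from $\EE F(\pi_t,t)\le F(\pi_0,0)$.
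\finprf

\subsection{An almost conserved law}

From now on, $\pi_s$ denotes the part of the configuration seen from the characteristic:
\[
\pi_s(k)=\gamma_s(k_0+\lfloor vs\rfloor+k),\qquad|k|\le2W .
\]
By \eqref{eq:h}, the quantity $s-\ell(\pi_s(k))$ appearing in \eqref{eq:X} is the height at this site. Let $\sigma$ be the first time $s$ at which $\pi_s$ is not flat at time $s$.

\begin{prop}\label{pr:comp}
Suppose that $\pi_0$ is flat at time $0$, and let $0\le s\le t-\tau$ and $t\le KT$. The total variation distance between the laws of $X(\pi_{s\wedge\sigma},s\wedge\sigma,t)$ and $X(\pi_0,0,t)$ is negligible.
\end{prop}
\prf Consider a path which is flat at a time $u\le s$, or within $O(1)$ of such a path. By \eqref{eq:par}, w.o.p.\ the term $k'=k$ in the second line of \eqref{eq:X} is at least $-CD$, whereas the terms with $|k'|\ge2W-2$ are at most $CD-cW^2/T$. Since $W^2/T\gg D$, the vertices near the ends can be deleted without changing $X$, w.o.p. The same then holds for their upper neighbours.

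Take $\Gamma=\Gamma_t$ and $|\Phi|\le1$, and apply Dynkin's formula to $F(\pi_u,u)$ up to time $s\wedge\sigma$. By (R1), (R2) and \eqref{eq:back}, the exchanges at interior vertices cancel against $\partial_uF$. What remains are at most two end terms of \eqref{eq:back}, the exchanges that move an end vertex, and the $O(T)$ deterministic shifts of the window. Each of these only affects vertices near the ends, so it changes $F$ by a negligible amount. Hence $\EE F(\pi_{s\wedge\sigma},s\wedge\sigma)-F(\pi_0,0)$ is negligible, uniformly in $\Phi$.
\finprf

\subsection{Propagation of flatness}

We now remove the stopping time. Here all the modes have to be used together.

\begin{prop}\label{pr:flat}
Suppose that $\gamma_0(k)=k\rho+O(D)$ uniformly in $k\in\ZZ$. Then w.o.p.
\[
\gamma_t(k)=k\rho-tj+O(D)\qquad\text{for all }t\le KT,\ |k|\le T^2 .
\]
\end{prop}
\prf By \eqref{eq:h} and proposition \ref{pr:modes}, $|\gamma_t(k)-k\rho+tj|$ is comparable to $\max_r|h_r(k,t)|$. Choose $A$ with $|h_r(k,0)|\le AD$ for all $r,k$. We show that the heights stay in $[-(A+2)D,(A+2)D]$. W.o.p., each clock with $|k|\le T^3$ rings $O(T)$ times in all, and at most $T^{0.1}$ times in any unit time interval.

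\emph{Lower bound.} The vertex $\gamma_t(k)$ is one of polynomially many points $N=k\rho+O(T)$. Fix $r$ and such a point, and let $N_0=\gamma_0(k')$. The quantity
\[
q(N-N_0\wedge N)=\sum_{\beta>r}\frac{(N-N_0)_\beta^+}{a_\beta^2}-\sum_{\alpha\le r}\frac{(N_0-N)_\alpha^+}{a_\alpha^2}
\]
has bounded increments in $k'$. It is non-negative for $k'\le k-CT$ and non-positive for $k'\ge k+CT$. Choose $k'=k+O(T)$ for which it is $O(1)$. By lemmas \ref{lem:one} and \ref{lem:pp}, w.o.p.\ $N$ is not visited before the time
\[
\ell(N-N_0\wedge N)-T^{0.34}\ \ge\ \ell(N)-\ell(N_0)-T^{0.34}.
\]
Hence $h_r(k,t)\ge h_r(k',0)-T^{0.34}\ge-(A+1)D$ for all $t\le KT$ and $|k|\le T^3$.

\emph{Upper bound.} For an integer $m\le KT$, let $\Omega_m$ be the event that $|h_r(k,s)|\le(A+2)D$ for all $r$, all $s\le m$ and all $|k|\le T^3-mT^{3/2}$. It is enough to show that $\PP(\Omega_m\setminus\Omega_{m+1})$ is negligible. Fix $r$ and a site $k$ in the range of $\Omega_{m+1}$. Take $k_0=k-\lfloor vm\rfloor$ and $t=m+T$. For a suitable $C_1=C_1(A)$, we have $\sigma\ge m$ on $\Omega_m$. By \eqref{eq:par}, w.o.p.
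\[
X(\pi_0,0,t)(0)\le AD+T^{0.34},\qquad\text{and}\qquad X(\pi_m,m,t)(0)\ge h_r(k,m)-T^{0.34}\ \text{ on }\Omega_m .
\]
Proposition \ref{pr:comp} transfers the first bound to $X(\pi_m,m,t)(0)$ on $\Omega_m$. So $h_r(k,m)\le(A+1)D$ there, outside a negligible event. During the next unit of time the height changes by $O(T^{0.1})$.
\finprf

\section{Proof of the main theorem}

By (a) and the finite speed of propagation, we may modify the initial state outside $[-KT,KT]$, with $K$ large, so that proposition \ref{pr:flat} applies.

\subsection{One mode at one time}

\begin{prop}\label{pr:one}
For $i\in\mathcal I$ and $s>0$, $\fh_i^T(s,\cdot)$ converges tamely to $\fh(s,\cdot\,;f_i)$.
\end{prop}
\prf After a translation we may take $o=0$ and $k_0=0$. Put $t=sT$, $\tau'=T^{0.96}$ and $t'=t-\tau'$. Write $H_u(k)=u-\ell(\pi_u(k))$ for the height in the window, and define
\[
X^+=X(\pi_t,t,t+\tau),\qquad X^-=X(\pi_{t'},t',t'+\tau).
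\]
By propositions \ref{pr:flat} and \ref{pr:comp}, their laws are at negligible distance from those of $X(\pi_0,0,t+\tau)$ and $X(\pi_0,0,t'+\tau)$. By proposition \ref{pr:lpp}, both converge tamely, after rescaling, to $\fh(s,\cdot\,;f_i)$. We claim that w.o.p.
\begin{equation}\label{eq:sand}
X^-(k)-T^{0.33}\ \le\ H_t(k)\ \le\ X^+(k)+T^{0.33}\qquad(|k|\le W).
\end{equation}

The upper bound follows from \eqref{eq:par} by keeping the term $k'=k$ in $X^+$. For the lower bound, apply lemmas \ref{lem:one} and \ref{lem:pp} from time $t'$, with $N_0=\pi_{t'}(k')$ and every $N=\Gamma_t(k)+O(D)$. Here $N_0\preceq N$, and $\pi_t(k)$ is w.o.p.\ one of these points $N$. This gives
\[
H_t(k)\ge\max_{k'}\big[H_{t'}(k')-C(k-k')^2/\tau'\big]-T^{0.325}.
\]
On the other hand, \eqref{eq:par} gives
\[
X^-(k)\le\max_{k'}\big[H_{t'}(k')-c(k-k')^2/\tau\big]+T^{0.325}.
\]
Since $\tau'\gg\tau$, the claim follows.

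Any joint limit of the rescaled pair $(X^-,X^+)$ consists of two ordered continuous functions with the same law. They are therefore equal, and \eqref{eq:sand} gives the locally uniform convergence of the height. The linear upper bound follows from \eqref{eq:sand} for $|k|\le W$. For $|k|>W$ it follows from proposition \ref{pr:flat}, because $D/S\ll W/\Lambda$.
\finprf

\subsection{Several modes and several times}

The lines $s\mapsto o+v_rs$, $(r,o)\in\mathcal I$, are distinct by \eqref{eq:inter}, so they meet at finitely many times. Choose a countable dense set of times containing $0$, these meeting times and the times of interest. By proposition \ref{pr:one}, the $\fh_i^T$ have joint subsequential limits $\fh_i$ on this set. Let $(\mathcal F_s)$ be their joint filtration and let $P_s$ be the transition kernel of the KPZ fixed point.

By propositions \ref{pr:flat} and \ref{pr:one}, the state at time $sT$ again satisfies (a) in probability and (b) in law. Apply proposition \ref{pr:one} to it. For $s'>s$, the law of $\fh_i(s')$ given $\mathcal F_s$ is then $P_{s'-s}(\fh_i(s),\cdot)$. In particular, each $\fh_i$ is a KPZ fixed point started from $f_i$. It remains to prove that
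\begin{equation}\label{eq:prod}
\text{the law of }(\fh_i(s'))_{i\in\mathcal I}\text{ given }\mathcal F_s\text{ is }\ \bigotimes_{i\in\mathcal I}P_{s'-s}(\fh_i(s),\cdot).
\end{equation}

Suppose first that $s'-s$ is small compared with the distances between the lines at time $s$. Given the state at time $sT$, the restrictions of the $\fh^T_i(s',\cdot)$ to a compact set are w.o.p.\ functions of disjoint sets of clocks, by the finite speed of propagation. This proves \eqref{eq:prod} in that case. By composition of kernels, \eqref{eq:prod} holds whenever $[s,s']$ contains no meeting time. By the continuity of $\fh(s,\cdot\,;f)$ in $(s,f)$, it still holds when $s$ or $s'$ is a meeting time. Composing once more, it holds for all $s<s'$. This identifies the limit and proves theorem \ref{th:main}.
\finprf

\section{Application to stationary states}

Consider a stationary and translation invariant state with densities $\rho$, such that
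\begin{equation}\label{eq:mom}
\EE\,|\gamma_0(k)-k\rho|^p\le C_p\,|k|^{p/2}\qquad\text{for all }p\ge2,\ k\in\ZZ .
\end{equation}

\begin{prop}\label{pr:ex}
Such a state exists for all positive densities in Karimipour's model with any $n$, and in the AHR model with any rates.
\end{prop}
\prf In Karimipour's model the product measures are stationary \cite{Kar}.

For $n=3$, normalise $x_1-y_3=1$. The stationary weight on a ring is a product over the blocks delimited by the letters $2$ \cite{DJLS,RSS}. A block has weight $\langle\mathsf W|\cdots|\mathsf V\rangle$, where the letters $1$ and $3$ are replaced by $\mathsf D$ and $\mathsf E$, with
\[
\mathsf{DE}=\mathsf D+\mathsf E,\quad(x_1-y_2)\mathsf D|\mathsf V\rangle=|\mathsf V\rangle,\quad(x_2-y_3)\langle\mathsf W|\mathsf E=\langle\mathsf W|,\quad\langle\mathsf W|\mathsf V\rangle=1 .
\]
Put $a=x_1-z_1$ and $b=z_2-y_3$, so that $0<a<x_1-y_2$, $0<b<x_2-y_3$ and $a+b<1$. Give the letters $1$ and $3$ the fugacities $\xi_1=a(1-b)$ and $\xi_3=b(1-a)$. Since $1-\xi_1\mathsf D-\xi_3\mathsf E=(1-a\mathsf D)(1-b\mathsf E)$, the total weight of all blocks is
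\[
Z=\Big(1-\frac a{x_1-y_2}\Big)^{-1}\Big(1-\frac b{x_2-y_3}\Big)^{-1}.
\]
The series converges near $(\xi_1,\xi_3)$, because $(a,b)$ is the smallest positive solution of $a=\xi_1+ab$, $b=\xi_3+ab$, and the conditions on $(a,b)$ are open. So the length of a block has an exponential tail. Rings made of more and more independent blocks converge locally to a stationary renewal state on $\ZZ$, which satisfies \eqref{eq:mom}. The mean numbers $m_1,m_3$ of letters in a block obey $d\log Z=m_1\,d\log\xi_1+m_3\,d\log\xi_3$. The coefficients of $da$ and $db$ say that $\ell_1$ and $\ell_2$ vanish on $(m_1,1,m_3)$. Hence the densities are $\rho$.
\finprf

The stationary KPZ fixed point $\fh^{\rm st}$ is started from a two-sided Brownian motion $\mathcal B$ with variance $2|w|$. The variable $\fh^{\rm st}(1,w)$ has the Baik--Rains distribution \cite{BR,CFS}, and
\[
f_{\rm KPZ}(w)=\tfrac14\,\partial_w^2\,\mathrm{Var}\,\fh^{\rm st}(1,w)
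\]
is the Pr\"ahofer--Spohn function \cite{PS}. The density of the mode $r$ is $\phi_r(k,t)=-\ell_r(e_{\eta_t(k)})$. It has mean zero.

\begin{thm}\label{th:stat}
In a stationary state as above, and in particular in the states of proposition \ref{pr:ex}, the following holds.
\begin{itemize}
\item[(i)] The $\fh^T_i$, $i\in\mathcal I$, converge in the sense of theorem \ref{th:main} to independent stationary KPZ fixed points. In particular, the $h_r(v_rT,T)/(\kappa_rT)^{1/3}$ converge to independent Baik--Rains variables.
\item[(ii)] For all modes $a,b,r$ and every smooth function $\psi$ with compact support,
\[
\lim_{T\to\infty}\ \sum_{k\in\ZZ}\EE\big[\phi_a(k,T)\,\phi_b(0,0)\big]\ \psi\Big(\frac{k-v_rT}{\Lambda_r}\Big)=\delta_{ar}\,\delta_{br}\ \chi_r\int\psi(w)f_{\rm KPZ}(w)\,dw .
\]
\end{itemize}
\end{thm}
\prf (i) By \eqref{eq:mom} and Kolmogorov's criterion, (a) holds w.o.p., the functions $\fh_i^T(0,\cdot)$ are tight, and so are the variables $\sup_w|\fh_i^T(0,w)|/(1+|w|)^{2/3}$. Take a subsequence along which these functions converge jointly. By translation invariance, the limit law $\nu_r$ of $\fh^T_{r,o}(0,\cdot)$ does not depend on $o$. By theorem \ref{th:main}, it is enough to show that the limits are independent copies of $\mathcal B$.

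Fix $s>0$. By stationarity, the family $\fh^T_{r,o}(0,\cdot)$ has the same law as the family $\fh^T_{r,o-v_rs}(s,\cdot)-\fh^T_{r,o-v_rs}(s,0)$. For bounded continuous functionals $\Phi_i$, theorem \ref{th:main} gives, along a further subsequence,
\[
\lim\EE\prod_i\Phi_i\big(\fh_i^T(0,\cdot)\big)=\EE\prod_i\Phi_i^s(f_i),\qquad\Phi^s_i(f)=\EE\,\Phi_i\big(\fh(s,\cdot\,;f)-\fh(s,0;f)\big),
\]
where $f_{r,o}$ has marginal law $\nu_r$. If $f(w)=o(|w|)$, then $\fh(s,\cdot\,;f)-\fh(s,0;f)$ converges in law to $\mathcal B$ as $s\to\infty$ \cite[theorem 2.1]{BSS}. Hence $\Phi_i^s\to\EE\,\Phi_i(\mathcal B)$ in $L^1(\nu_r)$. Whatever the joint law of the $f_i$, the right-hand side tends to $\prod_i\EE\,\Phi_i(\mathcal B)$.

(ii) By \cite{DM}, $\psi$ is a finite sum of functions $\int\psi_1(\cdot+w')\psi_2(w')\,dw'$ with $\psi_1,\psi_2$ smooth and compactly supported. Consider one of them, and set
\[
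Y=\Lambda_r^{-1/2}\sum_k\phi_a(k,T)\,\psi_1\Big(\frac{k-v_rT}{\Lambda_r}\Big),\qquad Y'=\Lambda_r^{-1/2}\sum_k\phi_b(k,0)\,\psi_2\Big(\frac k{\Lambda_r}\Big).
\]
By translation invariance, the sum in (ii) is $\EE[YY']+o(1)$, since Riemann sums of such functions have negligible errors. After summation by parts, $Y$ and $Y'$ are linear functionals of $\fh^T_{a,v_r-v_a}(1,\cdot)$ and $\fh^T_{b,0}(0,\cdot)$. They are centred, and all their moments are bounded by \eqref{eq:mom} and stationarity. So we may pass to the limit using (i). Unless $a=b=r$, the pairs $(a,v_r-v_a)$ and $(b,0)$ differ, and the limit is $0$. If $a=b=r$, then $S_r^2/\Lambda_r=\chi_r/2$ and the limit is
\[
\frac{\chi_r}2\iint\psi_1'(w)\psi_2'(w')\ \EE\big[\fh^{\rm st}(1,w)\,\fh^{\rm st}(0,w')\big]\,dw\,dw' .
\]
Up to functions of $w$ alone or of $w'$ alone, the expectation equals $-\frac12\mathrm{Var}\,\fh^{\rm st}(1,w-w')$. Two integrations by parts give the result.
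\finprf

\section{Conclusion}

The rates $x_\alpha-y_\beta$ selected by the Baxterisation are additive across each of the $n-1$ ways of cutting the species into particles and holes. Each cut gives one KPZ mode, and there are exactly enough cuts to control all the conserved quantities.

Several questions remain. Theorem \ref{th:main} holds for all rates, but for $n\ge4$ we have checked the hypothesis \eqref{eq:mom} of theorem \ref{th:stat} only in Karimipour's model. We expect it to hold in general. We have not treated initial states with a macroscopic profile, where the characteristics are curved and may enter shocks. Finally, the method relies on total asymmetry and on the additivity of the rates, and the decoupling hypothesis for more general systems is still open.

\appendix
\section{Proofs of lemmas \ref{lem:pp} and \ref{lem:tight}}\label{app}

Consider a rectangle with row parameters $a_1,\dots,a_I$ and column parameters $b_1,\dots,b_J$ in a fixed compact subset of $(0,\infty)$, and let $m=I+J$. For small $|\zeta|$,
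\[
M(\zeta)=\sum_i\frac1{a_i-\zeta}+\sum_j\frac1{b_j+\zeta}=\ell-\zeta q+O(m\zeta^2),\qquad cm\le M''\le Cm .
\]
Add boundary cells $(0,j)$ of rate $b_j+\zeta$ and $(i,0)$ of rate $a_i-\zeta'$, with weight $0$ at $(0,0)$. Let $G^{\zeta,\zeta'}(i,j)$ be the passage time from $(0,0)$ to the cell $(i,j)$, which we identify with its top vertex.

For $\zeta=\zeta'$ the model is stationary \cite{BCS,Em}. The increments of $G^{\zeta,\zeta}$ along a path are independent and, up to sign, exponential with rates $b_j+\zeta$ and $a_i-\zeta$. For $N\preceq N'$, the difference $G^{\zeta,\zeta}(N')-G^{\zeta,\zeta}(N)$ has the law of the stationary passage time of the rectangle between $N$ and $N'$, and it is at least $G(N,N')$.

Changing the rates of the cells $(0,j)$ from $b_j+\zeta'$ to $b_j+\zeta$ has density $e^{-(\zeta-\zeta')G(0,J)}\prod_j\frac{b_j+\zeta}{b_j+\zeta'}$. Together with stationarity, this gives the identity of \cite{Ra,EJS},
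\begin{equation}\label{eq:rains}
\EE\exp\big((\zeta-\zeta')\,G^{\zeta,\zeta'}(I,J)\big)=\exp\int_{\zeta'}^{\zeta}M .
\end{equation}
By Markov's inequality, for $\zeta>\zeta'$,
\begin{equation}\label{eq:mark}
\PP\Big(G^{\zeta,\zeta'}\ge\max_{[\zeta',\zeta]}M+\lambda\Big)\le e^{-(\zeta-\zeta')\lambda},\qquad\PP\Big(G^{\zeta',\zeta}\le\min_{[\zeta',\zeta]}M-\lambda\Big)\le e^{-(\zeta-\zeta')\lambda}.
\end{equation}

\paragraph{Upper bound in lemma \ref{lem:pp}.} By symmetry, assume $q\ge0$. Take $\zeta'=\delta q/m$ and $\zeta=\zeta'+\delta m^{-1/3}$ with $\delta$ small. Then $M\le\ell-cq^2/m+Cm^{1/3}$ on $[\zeta',\zeta]$. Since $G\le G^{\zeta,\zeta'}$, the bound follows from \eqref{eq:mark}.

\paragraph{Lower bound in lemma \ref{lem:pp}.} As $\eps$ is arbitrary, it is enough to obtain the error $CT^{9\eps}m^{1/3}$. If $|q|\ge cm$ or $m\le T^{9\eps}$, use $G\ge0$. Otherwise $M'(\zeta)=0$ for some $\zeta=O(q/m)$, and $M(\zeta)\ge\ell-Cq^2/m$. The shift $(a_i,b_j)\to(a_i-\zeta,b_j+\zeta)$ does not change the weights and replaces $(\ell,q)$ by $(M(\zeta),0)$. So we may assume $q=0$.

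We first find a good starting cell near the first corner. Take $\zeta=-\zeta'=m^{-1/3}$. Since $M\ge\ell$, \eqref{eq:mark} gives $G^{\zeta',\zeta}\ge\ell-T^\eps m^{1/3}$ w.o.p. Suppose that the optimal chain follows the boundary for $k$ cells and then enters the rectangle at the cell $p$. Let $\bG_p$ be the centred passage time from $p$ to $(I,J)$. By concentration of the boundary sums and by the upper bound, w.o.p.
\[
G^{\zeta',\zeta}-\ell\le\bG_p+Ckm^{-1/3}+T^\eps k^{1/2},\qquad\bG_p\le-c(k-1)^2/m+T^\eps m^{1/3}.
\]
It follows that $k\le T^\eps m^{2/3}$ and $\bG_p\ge-T^{2\eps}m^{1/3}$.

Now let $L=\lceil T^{2\eps}m^{2/3}\rceil\ll m$, and extend the array with further rows and columns. The rectangle from $(L,-L)$ to $(I,J)$ has $q=O(L)$. We apply the previous step to it after a shift of size $O(L/m)$, which changes the centrings by $O(L^2/m)$. This gives a cell $p$ at distance $o(L)$ from $(L,-L)$ whose centred passage time to $(I,J)$ is at least $-CL^2/m$. In the same way, there is a cell $p'$ at distance $o(L)$ from $(I+L,J-L)$ with the same bound for the passage time from $(1,1)$. The two optimal chains must cross. Exchanging their ends gives, for passage times between cells,
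\[
\bG\big((1,1),(I,J)\big)\ \ge\ \bG\big((1,1),p'\big)+\bG\big(p,(I,J)\big)-\bG(p,p').
\]
The upper bound holds simultaneously for all $p,p'$. So the right-hand side is w.o.p.\ at least $-CT^{4\eps}m^{1/3}$.
\finprf

\paragraph{Proof of lemma \ref{lem:tight}.} On a rectangle containing both paths, take $\zeta=\mp(\mu+1)/(2S)$ and put $Z_\pm=(G^{\zeta,\zeta}-\ell)/S$. Then $\bG(N,N')/S\le Z_\pm(N')-Z_\pm(N)$.

Along a path, $SZ_\pm$ has independent increments of bounded variance. A step $e_\alpha$ has mean $-\zeta q(e_\alpha)+O(\zeta^2)$. Kolmogorov's inequality on dyadic ranges of $w$ gives a tight variable $B_1$ such that
\[
\big|Z_\pm(N)-Z_\pm(N_0)\mp(\mu+1)\,w(N)\big|\le B_1+|w(N)|\qquad(N\in\Pi),
\]
and similarly on $\Pi'$.

Next, $Z_\pm(N_0')-Z_\pm(N_0)$ is bounded above by a tight variable. Indeed, an optimal chain of the stationary model uses only one of the two boundaries. The upper tail of $G^{\zeta,\zeta}$ is therefore at most the sum of the upper tails of $G^{\zeta,\zeta-1/S}$ and $G^{\zeta+1/S,\zeta}$. For the rectangle between $N_0$ and $N_0'$, we have $M=\ell+O(S)$ on both intervals, and \eqref{eq:mark} applies.

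Choosing the better of the two signs, and writing $w=w(N)$, $w'=w(N')$, we obtain
\[
\bG(N,N')/S\le B+|w|+|w'|-(\mu+1)|w-w'|\le B-\mu|w|+(\mu+2)|w'|
\]
with $B$ tight.
\finprf

\end{document}
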